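\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Regularity on convex domains and decoupled methods]{Regularity on convex domains and decoupled finite element methods for a fourth-order exterior differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fourth-order exterior differential equation, generalized Stokes equation, convex domain, elliptic regularity, decoupled finite element method}
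\subjclass[2020]{35B65, 35Q35, 58J10, 65N15, 65N30}

\begin{abstract}
The generalized Stokes equation for differential forms is shown to have $H^2\times H^1$ regularity on every bounded convex domain, for every dimension and every form degree. Special cases are the $H^2$ regularity of the no-slip Stokes problem and the $H^3$ regularity of the clamped biharmonic problem on arbitrary convex domains. As a consequence, the error estimates of Cui and Huang for decoupled finite element methods hold on all convex polytopes without their regularity hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$ ($d\ge2$) be a bounded convex domain and $0\le j\le d-1$. We consider the fourth-order exterior differential equation: find a $j$-form $u\in H_0\Lambda^j$ with $\dd u\in H_0^1\Lambda^{j+1}$ such that
\begin{equation}\label{fourth}
-\delta\Delta\dd u=f,\qquad \delta u=g\qquad\text{in }\Omega,
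\end{equation}
where $\delta f=0$. Building on \cite{ChenHuang,Gallistl}, Cui and Huang \cite{CuiHuang} split \eqref{fourth} into two second-order problems and a generalized Stokes equation for a form $\phi$ of degree $\ell=j+1$,
\begin{equation}\label{stokes}
-\Delta\phi+\delta p=F,\quad \dd\phi=0\quad\text{in }\Omega,\qquad \phi=0\quad\text{on }\partial\Omega,
\end{equation}
and discretized the splitting with elements of degree $k\geq1$. Their main result \cite[Theorem 4.17]{CuiHuang} is $\|u-u_h\|+\|\dd(u-u_h)\|=O(h^{k+1})$. It rests on the hypothesis that \eqref{stokes} has the regularity
\begin{equation}\label{reg}
\|\phi\|_2+\|p\|_1\le C\|F\|,
\end{equation}
which they quote for convex polytopes with $d\le3$ and $j\ge d-2$.

The estimate \eqref{reg} contains three classical questions.
\begin{itemize}[leftmargin=*]
\item For $\ell=d$, it is the $H^2$ regularity of the Poisson equation, which holds on all convex domains \cite{Grisvard}.
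\item For $\ell=d-1$, it is the $H^2\times H^1$ regularity of the no-slip Stokes problem. This is known for convex polygons \cite{KelloggOsborn} and convex polyhedra in $\R^3$ \cite{Dauge,MazyaRossmann}. Tolksdorf \cite[Problem 4.8]{Tolksdorf} asks whether it holds on arbitrary convex domains. For Neumann conditions it does; see \cite{Tolksdorf,MiaoPeng}.
\item For $\ell=1$, it is the $H^3$ regularity of the clamped biharmonic problem; see \cite{BlumRannacher} for convex polygons. Mayboroda and Maz'ya \cite{MayborodaMazya} bounded the second derivatives on all convex domains, for smooth compactly supported loads.
\end{itemize}
General plane convex domains were studied by Kozlov and Maz'ya \cite{KozlovMazya} with methods specific to the plane, and we claim no novelty for $d=2$. We know of no earlier proof of \eqref{reg} for general convex domains with $d\ge3$ and $\ell<d$, nor for convex polytopes with $2\le\ell\le d-2$.

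We prove \eqref{reg} for all bounded convex domains, all $d$ and all $\ell$ (Theorem~\ref{thm:reg} and Remark~\ref{rem:top}). The error estimates of \cite{CuiHuang} then hold on every convex polytope. Moreover, with no smoothness assumption on the solution,
\[
\|\dd(u-u_h)\|+\|\phi-\phi_h\|+h|\phi-\phi_h|_1+h\|p-p_h\|\lesssim h^2\|f\|
\]
(Theorem~\ref{thm:fem}).

The proof of \eqref{reg} has three parts. On convex cones we show that the operator pencil of \eqref{stokes} has no eigenvalue in the strip relevant to $H^2$. The pencil method is classical \cite{KMR}, and strips for the Stokes system in any dimension are given in \cite{DindosMazya}; the intermediate degrees need an additional argument, based on a weighted $L^2$ estimate of H\"ormander type. Near an almost flat convex boundary, we obtain the $H^2$ estimate from the Gaffney inequality and a nonlinear Lipschitz relation between the traces of $\delta\phi$ and $\nabla\phi$. An induction on the volume density joins the two. This last part is modelled on dimension reduction \cite{Federer} and quantitative stratification \cite{CheegerNaber}.

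Section~\ref{sec:pre} introduces weak and local solutions of \eqref{stokes}. Section~\ref{sec:cone} treats cones, and Section~\ref{sec:reg} proves the regularity theorem. The finite element error estimates are derived in Section~\ref{sec:fem}.

\section{Generalized Stokes equation}\label{sec:pre}

\subsection{Notation}
We use the spaces of differential forms of \cite{AFW,CuiHuang}. In particular, $H_0\Lambda^i$ consists of the $L^2$ forms with $\dd v\in L^2$ and zero tangential trace, and $-\Delta=\dd\delta+\delta\dd$. We write $\|\cdot\|_G$ for the $L^2(G)$ norm, $|v|_{m,G}=\|\nabla^mv\|_G$, and $\|\cdot\|_{-1,G}$ for the norm dual to $|\cdot|_{1,G}$ on $H^1_0(G)$. The domain is omitted when it is clear. Let $\rho_G=\dist(\cdot,\partial G)$, and let $B_r(y)$ be the open ball, with $B_r=B_r(0)$. The interior product with a vector $\nu$ is $\iota_\nu$. Unless stated otherwise, $1\le\ell\le d-1$.

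Let $\mathcal C$ be the family of open convex sets $\Omega\subset\R^d$, bounded or not, with $0\in\overline\Omega$. Put
\[
\Theta(\Omega)=\frac{|\Omega\cap B_1|}{|B_1|},\qquad
\dist_1(\Omega,\Omega')=\frac{|(\Omega\triangle\Omega')\cap B_1|}{|B_1|},\qquad
\Omega_{y,r}=\frac{\Omega-y}{r}.
\]
For $y\in\overline\Omega$, the set $\Omega_{y,r}\in\mathcal C$ increases as $r$ decreases. We equip $\mathcal C$ with the pseudometric $\dist_1$. By Blaschke's selection theorem, $\{\Theta\ge\theta\}$ is compact for each $\theta>0$. If $\Omega_i\to\Omega$, then $\overline{\Omega_i\cap B_1}\to\overline{\Omega\cap B_1}$ in the Hausdorff distance, and each compact subset of $\Omega\cap B_1$ eventually lies in $\Omega_i$. Cones are open and have their vertex at $0$.

We shall use four known results.

\emph{Gaffney inequality} \cite{Mitrea,CDK}. On a bounded convex domain, every $v\in H_0\Lambda^i$ with $\delta v\in L^2$ lies in $H^1$, and
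\begin{equation}\label{gaffney}
|v|_1^2\le\|\dd v\|^2+\|\delta v\|^2 .
\end{equation}
In particular, $|v|_2\le\|\Delta v\|$ for $v\in H^1_0$ with $\Delta v\in L^2$.

\emph{Hardy inequality} \cite{MMP}. On a bounded convex domain $\Omega$, one has $\|v/\rho_\Omega\|\le2|v|_1$ for $v\in H_0^1$. Hence
\begin{equation}\label{hardy}
\|F\|_{-1,G}\le2\|\rho_\Omega F\|_G\qquad\text{for open }G\subset\Omega.
\end{equation}

\emph{Bogovski\u\i\ operator} \cite[Section 3]{CostabelMcIntosh}. Let $G\subset B_1$ be a convex domain containing a ball of radius $r_0$. There are operators $T:L^2\Lambda^i(G)\to H^1_0\Lambda^{i-1}(G)$, bounded in terms of $d$ and $r_0$ and preserving $C_0^\infty(G)$, such that on $C_0^\infty\Lambda^i(G)$
\begin{equation}\label{bog}
\dd Tv+T\dd v=v\quad(1\le i<d),\qquad \dd Tv=v-\vartheta\int_Gv\quad(i=d).
\end{equation}
Here $\vartheta$ is a fixed smooth $d$-form of integral one supported in that ball.

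\emph{Weighted $L^2$ estimate} \cite[Theorem 3.1]{JiLiuYu}. Let $K\subset\R^n$ be a convex domain and let $V-|x|^2/2$ be convex on $K$. Every closed $i$-form $\omega\in L^2(e^{-V})$, $i\ge1$, can be written as $\omega=\dd v$ with
\begin{equation}\label{hormander}
i\int_K|v|^2e^{-V}\le\int_K|\omega|^2e^{-V}.
\end{equation}
The reference assumes $V\in C^2$. In general one mollifies $V$ on an exhaustion of $K$ by convex domains, which only increases $V$, and takes a weak limit.

\subsection{Weak and local solutions}

\begin{lemma}\label{lem:pressure}
Let $G\subset B_1$ be a convex domain containing a ball of radius $r_0$. With $C=C(d,r_0)$, the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\omega\in H^{-1}\Lambda^\ell(G)$ and $\delta\omega=0$, then $\omega=\delta p$ with $\|p\|\le C\|\omega\|_{-1}$.
\item $\|v\|\le C(\|\nabla v\|_{-1}+\|v\|_{-1})$ for $v\in L^2(G)$.
\end{enumerate}
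\end{lemma}
\begin{proof}
Define $p$ by $(p,q)=\langle\omega,Tq\rangle$. For $\psi\in C_0^\infty$, \eqref{bog} gives $(p,\dd\psi)=\langle\omega,\psi-\dd T\psi\rangle=\langle\omega,\psi\rangle$. For (ii), regard $v$ as a $d$-form and pair it with $v=\dd Tv+\vartheta\int_Gv$.
\end{proof}

Let $\Omega$ be bounded and convex. The weak solution of \eqref{stokes} is the pair $(\phi,p)\in H_0^1\Lambda^\ell\times\dd H_0^1\Lambda^\ell$ with $\dd\phi=0$ and
\begin{equation}\label{weak}
(\nabla\phi,\nabla\psi)+(p,\dd\psi)=(F,\psi)\qquad\forall\,\psi\in H_0^1\Lambda^\ell .
\end{equation}
By \eqref{bog}, $\dd H^1_0\Lambda^\ell$ is closed in $L^2$; it is the pressure space of \cite{CuiHuang}. The Lax--Milgram theorem on closed forms and Lemma~\ref{lem:pressure} give existence, uniqueness and $\|\phi\|_1+\|p\|\le C\|F\|$.

For $\Omega\in\mathcal C$, a \emph{local solution with load $F\in L^2\Lambda^\ell(\Omega\cap B_1)$} is a closed form $\phi\in H^1\Lambda^\ell(B_1)$ that vanishes outside $\Omega$ and satisfies $\delta(\Delta\phi+F)=0$ in $G=\Omega\cap B_1$. By Lemma~\ref{lem:pressure}, it satisfies \eqref{weak} on $G$ with some $p\in L^2$ such that
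\begin{equation}\label{pbound}
\|p\|_G\le C(|\phi|_{1,B_1}+\|F\|_{-1,G}).
\end{equation}
Testing with $\chi\phi$, where $\chi\in C_0^\infty(B_1)$, gives
\begin{equation}\label{cacc}
\int\chi|\nabla\phi|^2=(F,\chi\phi)-(\nabla\phi,\nabla\chi\otimes\phi)-(p,\dd\chi\wedge\phi).
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\Omega_i\to K$ in $\mathcal C$, where $K\ne\R^d$ is a cone. Let $\phi_i$ be local solutions in $\Omega_i$ with $|\phi_i|_{1,B_1}\le1$ and $\|F_i\|_{-1,\Omega_i\cap B_1}\to0$. Then a subsequence converges, weakly in $H^1(B_1)$ and strongly in $H^1(B_r)$ for all $r<1$, to a local solution in $K$ with zero load.
\end{lemma}
\begin{proof}
For large $i$, $\phi_i$ vanishes on a quarter of $B_1$, so the sequence is bounded in $H^1(B_1)$. The pressures, extended by zero, are bounded in $L^2$ by \eqref{pbound}. Weak limits $(\phi,p)$ satisfy \eqref{weak} on $K\cap B_1$ with $F=0$, and $\phi$ is closed and vanishes outside $K$. Since $\phi_i\to\phi$ in $L^2$, the right side of \eqref{cacc} converges. Thus $\int\chi|\nabla\phi_i|^2\to\int\chi|\nabla\phi|^2$.
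\end{proof}

\begin{lemma}\label{lem:smooth}
If $\Omega$ is bounded, convex and smooth, then the weak solution satisfies $\phi\in H^2\Lambda^\ell$.
\end{lemma}
\begin{proof}
Let $\Psi_t$ be the flow of a smooth vector field $Y$ tangent to $\partial\Omega$. Its pullback preserves the closed forms in $H^1_0$. For such a form $\psi$, a change of variables gives
\[
(\nabla\Psi_t^*\phi,\nabla\psi)=(\nabla\phi,\nabla\Psi_{-t}^*\psi)+O(t)\|\phi\|_1\|\psi\|_1=(F,\psi)+O(t)\|F\|\|\psi\|_1 .
\]
Hence $|\Psi_t^*\phi-\phi|_1=O(t)$, and so $Y\cdot\nabla\phi\in H^1$. Therefore $\omega=\delta\phi$ has tangential derivatives in $L^2$, and $\Delta\omega=-\delta F\in H^{-1}$. In coordinates that flatten the boundary to $\{y_d=0\}$, all second derivatives of $\omega$ other than $\partial_d^2\omega$ lie in $H^{-1}$. The equation gives the same for $\partial_d^2\omega$. By J.-L.~Lions' lemma, $\partial_d\omega\in L^2$. Thus $\Delta\phi=-\dd\omega\in L^2$, and $\phi\in H^2$.
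\end{proof}

\section{Solutions in convex cones}\label{sec:cone}

In the first two subsections, $K\subset\R^n$ ($n\ge2$) is a convex cone whose closure contains no line, and $1\le\ell\le n$. The closure of $D=K\cap S^{n-1}$ lies in an open hemisphere, and the gnomonic projection maps $D$ onto a bounded convex domain.

\subsection{Inequalities on spherical domains}
Norms and operators in this subsection refer to $D$. Let $\Z_1$ be the space of closed forms in $H^1_0\Lambda^{\ell-1}(D)$. Let $\Z_2$ be the space of closed forms in $H_0^1\Lambda^\ell(D)$, required to have integral zero if $\ell=n-1$; for $\ell=n$ it is $\{0\}$. Pulling back the operator $T$, we obtain
\[
R:\Z_2\to H^1_0\Lambda^{\ell-1}(D),\qquad \dd R\beta=\beta,\qquad\|R\beta\|_1\le C\|\beta\|.
\]

On $S^{n-1}$, the eigenvalues of the Hodge Laplacian on exact $i$-forms, $1\le i\le n-1$, are $(k+i)(k+n-i)$ with $k\ge0$. The first eigenspace consists of the restrictions of constant $i$-forms \cite{IkedaTaniguchi}. We also recall the Weitzenb\"ock formula for $i$-forms,
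\begin{equation}\label{weitz}
\|\dd v\|^2+\|\delta v\|^2=\|\nabla v\|^2+i(n-1-i)\|v\|^2 .
\end{equation}

\begin{lemma}\label{lem:sphere}
For nonzero $a\in H_0^1\Lambda^{\ell-1}(D)$ and nonzero $\beta\in\Z_2$,
\begin{align}
\|\dd a\|^2+\|\delta a\|^2&>(n-1)\|a\|^2,\label{sph1}\\
\|\delta\beta\|^2&>2n\|\beta\|^2.\label{sph2}
\end{align}
\end{lemma}
\begin{proof}
Extend the forms by zero, and let $J$ be the antipodal map. If $1\le\ell-1\le n-2$, all eigenvalues on $(\ell-1)$-forms are at least $n-1$. Otherwise $a$ can be regarded as a function, and $a-a\circ J$ has mean zero and the same Rayleigh quotient. Likewise, $\beta-(-1)^\ell J^*\beta$ is exact, is orthogonal to the first exact eigenspace, and has the same Rayleigh quotient as $\beta$. This quotient is thus at least $(\ell+1)(n-\ell+1)\ge2n$. Equality is impossible in each case, because an eigenform is analytic and cannot vanish on an open set.
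\end{proof}

For $\ell=1$, the bound $2n$ in \eqref{sph2} is in \cite{MayborodaMazya}.

Let $\rho=\rho_K|_D$. Since $\rho_K$ is homogeneous of degree one with unit gradient, $|\nabla\rho|^2=1-\rho^2$ almost everywhere on $D$. As an infimum of linear functions that are positive on $D$, $\rho$ is superharmonic on $D$. For real $v\in C_0^\infty(D)$,
\[
0\le\Big\|\nabla v-\frac{v\nabla\rho}{2\rho}\Big\|^2=\|\nabla v\|^2-\frac12\Big(\nabla\frac{v^2}{\rho},\nabla\rho\Big)-\frac14\Big\|\frac{v\nabla\rho}{\rho}\Big\|^2 .
\]
By density and $|\nabla|\beta||\le|\nabla\beta|$, it follows that
\begin{equation}\label{sphhardy}
\|\nabla\beta\|^2\ge\tfrac14\|\beta/\rho\|^2-\tfrac14\|\beta\|^2\qquad\forall\,\beta\in H_0^1\Lambda^\ell(D).
\end{equation}

\begin{lemma}\label{lem:wpoincare}
Let $\ell\le n-1$, and let $P_0$ be an $\ell$-form on $D$ with $\rho P_0,\ \rho\,\delta P_0\in L^2$. Then there is an $\ell$-form $P$ with $\delta P=\delta P_0$ and
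\[
(n-\ell)(\ell+2)\|\rho P\|^2\le\|\rho\,\delta P_0\|^2 .
\]
\end{lemma}
\begin{proof}
Put $i=n-1-\ell$. Among the $i$-forms with $\dd v=\dd\star P_0$, let $v$ minimize $\|\rho v\|$. On $K$, consider $\tilde v=r^{i+1}v$, where $r=|x|$ and $v$ is pulled back by the radial projection. Take the weight $e^{-V}=\rho_K^2e^{-r^2/2}$. It is admissible in \eqref{hormander} because $\rho_K$ is concave.

Any form on $K$ with exterior derivative $\dd\tilde v$ restricts, on almost every sphere, to a form with exterior derivative $r^{i+1}\dd v$. So $\tilde v$ has the least weighted norm among such forms, and it satisfies \eqref{hormander} in degree $i+1$. Pointwise,
\[
|\tilde v|^2=r^2|v|^2,\qquad|\dd\tilde v|^2=(i+1)^2|v|^2+|\dd v|^2 .
\]
Since $\int_0^\infty r^{n+3}e^{-r^2/2}\dd r=(n+2)\int_0^\infty r^{n+1}e^{-r^2/2}\dd r$, we obtain
\[
(i+1)(n+2)\|\rho v\|^2\le(i+1)^2\|\rho v\|^2+\|\rho\,\dd v\|^2 .
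\]
Now take $P=\star^{-1}v$.
\end{proof}

\subsection{The operator pencil}
Set
\[
m=n-2\ell,\qquad\sigma=1-\frac m2,\qquad s_0=\Big(1-\frac m2\Big)^2,\qquad s_1=\Big(1+\frac m2\Big)^2 .
\]
With $t=\log|x|$, write an $\ell$-form on $K$ as
\begin{equation}\label{polar}
\phi=e^{\sigma t}\big(\dd t\wedge\alpha(t)+\beta(t)\big),
\end{equation}
where $\alpha(t)$ and $\beta(t)$ are forms on $D$. Then $\phi$ is closed if and only if $\dd\beta=0$ and $\dd\alpha=(\partial_t+\sigma)\beta$. Hence each smooth map $W=(\zeta,\beta):\R\to\Z:=\Z_1\times\Z_2$ defines a closed form through $\alpha=\zeta+(\partial_t+\sigma)R\beta$. A direct computation gives
\[
\delta\phi=e^{(\sigma-2)t}\big(\delta\beta-(\partial_t+\sigma+m)\alpha-\dd t\wedge\delta\alpha\big).
\]
Let $\phi'$ come from a compactly supported $W'$. Since $2(\sigma-2)-2(\ell-1)+n=0$, the powers of $e^t$ cancel in $(\delta\phi,\delta\phi')_K$, and
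\begin{equation}\label{energy}
(\nabla\phi,\nabla\phi')_K=(\delta\phi,\delta\phi')_K=\int_\R\langle\A(\partial_t)W,W'\rangle\,\dd t .
\end{equation}
The polynomial $\A(z):\Z\to\Z'$ is obtained by replacing $\partial_t$ with $z$ on $W$ and with $-z$ on $W'$. We complexify $\Z$ and extend all pairings bilinearly. Put
\[
s=z^2,\quad\mu=\sigma+z,\quad\mu'=\sigma-z,\quad\alpha=\zeta+\mu R\beta,\quad\alpha'=\zeta'+\mu'R\beta' .
\]
Thus $\mu\mu'=s_0-s$, and $\Z$ parametrizes the pairs with $\dd\alpha=\mu\beta$, respectively $\dd\alpha'=\mu'\beta'$. These two relations remove the cross terms:
\begin{align*}
\langle\A(z)W,W'\rangle&=\big(\delta\beta-(\mu+m)\alpha,\ \delta\beta'-(\mu'+m)\alpha'\big)+(\delta\alpha,\delta\alpha')\\
&=\fb(\beta,\beta')+\fq(\alpha,\alpha'),
\end{align*}
where
\begin{align*}
\fb(\beta,\beta')&=(\delta\beta,\delta\beta')-\big(2s+2-\tfrac{m^2}2\big)(\beta,\beta'),\\
\fq(\alpha,\alpha')&=(\delta\alpha,\delta\alpha')+(s_1-s)(\alpha,\alpha').
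\end{align*}

\begin{lemma}\label{lem:injective}
$\A(z)$ is injective for $|\Re z|\le1$.
\end{lemma}
\begin{proof}
Let $\A(z)W=0$, and note that $\Re s\le1$. If $\ell=n$, then $\beta=0$ and $\Re\fq(\alpha,\bar\alpha)=0$, so $\alpha=0$ by \eqref{sph1}. Assume from now on that $\ell\le n-1$. By \eqref{sph2},
\begin{equation}\label{bpos}
\fb(\beta,\bar\beta)>\tfrac{m^2}{2}\|\beta\|^2\qquad\text{if $s$ is real and }\beta\neq0 .
\end{equation}

\emph{Case 1: $s=s_0$.} Here $m\ge0$, so $s_1\ge s$. By \eqref{sph1}, a closed $\alpha$ with $\fq(\alpha,\bar\alpha)=0$ vanishes. If $\mu'=0$, the test pair $(\alpha',\beta')=(0,\bar\beta)$ gives $\beta=0$. Then $\dd\alpha=0$, and the test pair $(\bar\alpha,0)$ gives $\alpha=0$. If $\mu=0$, then $\dd\alpha=0$, and we test first with $(\bar\alpha,0)$ and then with $(\mu'R\bar\beta,\bar\beta)$.

In the other cases $\mu\mu'\ne0$. Put $a=\alpha/\mu$, so that $\beta=\dd a$. The test pair $(\mu'\bar a,\bar\beta)$ gives $Q=0$, where
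\begin{equation}\label{Q}
Q:=\fb(\beta,\bar\beta)+(s_0-s)\fq(a,\bar a).
\end{equation}

\emph{Case 2: $s\notin\R$.} The imaginary part of $Q=0$ reads
\[
2\|\beta\|^2+\|\delta a\|^2=(2\Re s-s_0-s_1)\|a\|^2 .
\]
The right side is nonpositive because $s_0+s_1\ge2$. So $a=0$ by \eqref{sph1}.

\emph{Case 3: $s<s_0$.} If $s\le s_1$, both terms of $Q$ are nonnegative, so $\beta=0$ and $\delta a=0$. If $s>s_1$, then $m<0$, and hence $n\ge3$. Now $2\|a\|^2\le\|\beta\|^2+\|\delta a\|^2$ by \eqref{sph1}. Also $s-s_1\le1$ and $(s_0-s)(s-s_1)\le(s_0-s_1)^2/4=m^2$. Therefore
\[
0=Q\ge\fb(\beta,\bar\beta)-\tfrac{m^2}2\|\beta\|^2+\tfrac12(s_0-s)\|\delta a\|^2 ,
\]
and again $\beta=0$ and $\delta a=0$. In both situations $a=0$.

\emph{Case 4: $s_0<s\le1$.} This forces $m\in\{1,2,3\}$, so $s<s_1$. As $z$ is real, we may take $a$ real. Put $\tau=s-s_0$. Then
\begin{equation}\label{bq}
\fb(\beta,\beta)=\tau\fq(a,a).
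\end{equation}
If $\ell=1$, then $n\geq 3$ and $\delta a=0$. Hence $\tau\fq(a,a)\le m^2\|a\|^2\le\frac{m^2}2\|\beta\|^2$, and \eqref{bpos} gives $a=0$.

Let $\ell\ge2$. Testing with $(\mu'b,\dd b)$, $b\in C_0^\infty\Lambda^{\ell-1}(D)$, shows that
\[
\xi:=\dd\delta a+(s_1-s)a=\delta P_0,\qquad P_0:=\tau^{-1}\big(\dd\delta\beta-(2s+2-\tfrac{m^2}2)\beta\big).
\]
By \eqref{energy}, the closed form $\phi$ defined by $e^{zt}W$ satisfies $\delta\Delta\phi=0$ in $K$, so it is biharmonic. Interior estimates on Whitney balls give $\rho_K\nabla^2\phi\in L^2(K\cap B_2\setminus B_1)$. Hence $a$ is smooth in $D$, and $\rho\xi,\rho P_0\in L^2(D)$.

Let $\rho_\varepsilon=(\rho-\varepsilon)_+$ and $M=\max\{4,2m\}$. Since $\delta\xi=0$ and $s_1-s<s_1-s_0=2m$,
\[
\fq(\rho_\varepsilon^2\xi,\rho_\varepsilon^2\xi)\le\int_D\big(4(1-\rho^2)+(s_1-s)\rho^2\big)\rho_\varepsilon^2|\xi|^2\le M\|\rho_\varepsilon\xi\|^2 .
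\]
Apply the Cauchy--Schwarz inequality for $\fq$ to $\|\rho_\varepsilon\xi\|^2=\fq(a,\rho_\varepsilon^2\xi)$ and let $\varepsilon\to0$. This gives $\|\rho\xi\|^2\le M\fq(a,a)$. By Lemma~\ref{lem:wpoincare}, $\xi=\delta P$ with
\[
\|\rho P\|^2\le\frac MN\,\fq(a,a),\qquad N=(\ell+m)(\ell+2).
\]
We have $\fq(a,b)=(P,\dd b)$ for $b\in C_0^\infty$. By dilation and mollification in the gnomonic chart, there are $b_i\in C_0^\infty$ with $b_i\to a$ and $\dd b_i\to\beta$ in $H^1$. By \eqref{sphhardy}, $\dd b_i/\rho\to\beta/\rho$ in $L^2$. Thus $\fq(a,a)=(P,\beta)\le\|\rho P\|\|\beta/\rho\|$, and so $\fq(a,a)\le(M/N)\|\beta/\rho\|^2$.

For $m=1,2,3$ respectively, $4\tau M\le12,16,18$ and $N\ge12,16,20$. Hence \eqref{bq} yields
\[
\fb(\beta,\beta)\le\tfrac14\|\beta/\rho\|^2 .
\]
On the other hand, $\ell(n-1-\ell)=\ell(\ell+m-1)\ge4$. By \eqref{weitz} and \eqref{sphhardy},
\[
\fb(\beta,\beta)\ge\tfrac14\|\beta/\rho\|^2+\big(4-\tfrac14-4+\tfrac12\big)\|\beta\|^2 .
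\]
So $\beta=0$, and then $a=0$ by \eqref{bq}.
\end{proof}

\begin{lemma}\label{lem:strip}
There is $\eta_0\in(0,\frac12)$ such that, for $1\le\ell\le n$ and $|\Re z|\le1+2\eta_0$, the operator $\A(z)$ is invertible and $\|\A(z)^{-1}\|\le C(1+|z|^2)$.
\end{lemma}
\begin{proof}
The form $(\delta\zeta,\delta\zeta')+(\delta\beta,\delta\beta')$ is coercive on $\Z$. Since $R$ is compact on $\Z_2$, $\A(z)$ is a compact perturbation of it. Thus $\A(z)$ is invertible whenever it is injective.

Let $|\Re z|\le2$ and let $|\Im z|$ be large. For any $W\in\Z$, define $a=\alpha/\mu$ and $Q$ as in \eqref{Q}. The numbers $-s$ and $(s_0-s)(s_1-s)$ have large positive real parts, so $\Re Q\ge c(\|a\|_1^2+\|\beta\|_1^2)$. Moreover $Q=\langle\A(z)W,W'\rangle$, where $W$ and $W'$ have norms at most $C|z|(\|a\|_1+\|\beta\|_1)$. This gives $\|\A(z)^{-1}\|\le C|z|^2$. The remaining part of the strip $|\Re z|\le1$ is compact, and Lemma~\ref{lem:injective} gives invertibility in a neighborhood of it.
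\end{proof}

\subsection{Decay near the spine}
Now let $K\subset\R^d$ be a convex cone. Its \emph{spine} is the subspace $L=\overline K\cap(-\overline K)$. Assume that $n=d-\dim L\ge2$. Then $K=K'\times L$, where $K'\subset\R^n$ is a cone as above. With $\eta_0$ from Lemma~\ref{lem:strip} for $K'$, put
\[
\gamma=1+\eta_0,\qquad \lambda=\gamma+\frac{d-n}2 .
\]

\begin{lemma}\label{lem:liouville}
Let $\phi\in H^1_{\rm loc}\Lambda^\ell(\R^d)$ be closed, vanish outside $K$, and satisfy $\delta\Delta\phi=0$ in $K$. If $|\phi|_{1,B_r}=O(r^\lambda)$ as $r\to\infty$, then $\phi=0$.
\end{lemma}
\begin{proof}
By \eqref{pbound}, \eqref{cacc} and scaling, every such solution $v$ satisfies
\[
|v|_{1,B_r}^2\le Cr^{-1}\|v\|_{B_{2r}}|v|_{1,B_{2r}} .
\]
Take $v=\phi(\cdot+y)-\phi$ with $y\in L$. Both $\|v\|_{B_r}$ and $|v|_{1,B_r}$ are $O(r^\lambda)$, so in fact $|v|_{1,B_r}=O(r^{\lambda-1/2})$. By iteration, all differences along $L$ of order greater than $2\lambda$ vanish. If $\phi\neq0$, a nonzero difference of maximal order is invariant under $L$. We may therefore assume that $\phi$ is invariant under $L$.

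Write $\phi=\sum_I\phi_I\wedge\dd y^I$, with forms $\phi_I$ on $\R^n$ and coordinates $y$ on $L$. Each $\phi_I$ is closed, vanishes outside $K'$, satisfies $\delta\Delta\phi_I=0$ in $K'$, and has $|\phi_I|_{1,B_r}=O(r^\gamma)$. If its degree is $0$, it vanishes. If its degree is $n$, then $\Delta\phi_I$ is a constant $c$ in $K'$. Testing with a dilated bump function gives $|c|r^n=O(r^{n/2-1+\gamma})$, so $c=0$. By this and Lemma~\ref{lem:pressure}, in all degrees $(\nabla\phi_I,\nabla\phi')=0$ for the test forms $\phi'$ in \eqref{energy}.

Represent $\phi_I$ by \eqref{polar}; by Stokes' theorem $\beta(t)\in\Z_2$. Mollifying $(\alpha,\beta)$ in $t$ replaces $\phi_I$ by an average of its dilates, and it suffices to show that each such average vanishes. So we may assume that $W$ is smooth and $\A(\partial_t)W=0$. By the Poincar\'e inequality on $D$, $W$ and its derivatives are $O(1+e^{\gamma t})$. For $\varepsilon>0$, let
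\[
\mathcal G(t)=\frac1{2\pi\mathrm i}\int_{\Re z=c}e^{zt+\varepsilon z^2}\A(z)^{-1}\,\dd z .
\]
By Lemma~\ref{lem:strip}, this is independent of $c\in[-1-2\eta_0,1+2\eta_0]$. Hence $\mathcal G$ and its derivatives are $O(e^{-(1+2\eta_0)|t|})$. We may integrate by parts to get
\[
0=\mathcal G*\A(\partial_t)W=(4\pi\varepsilon)^{-1/2}e^{-t^2/(4\varepsilon)}*W .
\]
Letting $\varepsilon\to0$ gives $W=0$.
\end{proof}

Put $U_r=\{x\in B_{1/2}:\dist(x,L)<r\}$. The blow-up in the next proof follows \cite{Simon}.

\begin{lemma}\label{lem:decay}
Every local solution in $K$ with zero load satisfies
\[
|\phi|_{1,U_r}\le C_Kr^\gamma|\phi|_{1,B_1}\qquad(0<r<\tfrac14).
\]
\end{lemma}
\begin{proof}
The set $U_r$ is covered by $Cr^{n-d}$ balls of radius $2r$ centered in $L\cap B_{1/2}$. By translation along $L$ and scaling, it suffices to prove $|\phi|_{1,B_r}\le Cr^\lambda|\phi|_{1,B_1}$ for $r\le1$.

Otherwise there are solutions $\phi_i$ and radii $t_i$ with $|\phi_i|_{1,B_1}=1$ and $t_i^{-\lambda}|\phi_i|_{1,B_{t_i}}\to\infty$. Let $r_i$ maximize $r^{-\lambda}|\phi_i|_{1,B_r}$ on $[t_i,1]$. Then $r_i\to0$. Suitable multiples $\psi_i$ of $\phi_i(r_i\,\cdot)$ satisfy $|\psi_i|_{1,B_1}=1$ and $|\psi_i|_{1,B_r}\le r^\lambda$ for $1\le r\le1/r_i$. By Lemma~\ref{lem:compact} on each ball, a subsequence converges in $H^1_{\rm loc}$. The limit is nonzero and contradicts Lemma~\ref{lem:liouville}.
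\end{proof}

\section{Regularity on convex domains}\label{sec:reg}

Call $\Omega_0\in\mathcal C$ \emph{good} if there are $\eta>0$, $r\in(0,1)$ and $C$ such that
\begin{equation}\label{good}
|\phi|_{2,\Omega\cap B_r}\le C\big(|\phi|_{1,B_1}+\|F\|_{\Omega\cap B_1}\big)
\end{equation}
for every bounded smooth $\Omega\in\mathcal C$ with $\dist_1(\Omega,\Omega_0)<\eta$ and every local solution $\phi$ in $\Omega$ that belongs to $H^2(\Omega\cap B_1)$. The good sets form an open family. On a compact family of good sets, $r$ and $C$ can be chosen uniformly. We shall show that all sets are good.

\subsection{Almost flat boundaries}

\begin{lemma}\label{lem:algebra}
Let $\nu,\nu'$ be unit vectors with $c=\nu\cdot\nu'>0$. If the $\ell$-covectors $b,b'$ satisfy $\nu\wedge b=\nu'\wedge b'=0$, then
\[
c\,|\iota_\nu b-\iota_{\nu'}b'|^2\le|\nu\otimes b-\nu'\otimes b'|^2 .
\]
\end{lemma}
\begin{proof}
Let $X=|\nu\otimes b-\nu'\otimes b'|^2=|b|^2+|b'|^2-2c\langle b,b'\rangle$, so that $X\ge c|b-b'|^2$. We have $|\iota_\nu b|=|b|$, $|\iota_{\nu'}b'|=|b'|$ and
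\[
\langle\iota_\nu b,\iota_{\nu'}b'\rangle=c\langle b,b'\rangle-\langle\nu'\wedge b,\nu\wedge b'\rangle .
\]
With $y=\nu'-\nu$, it follows that
\[
|\iota_\nu b-\iota_{\nu'}b'|^2-X=-2\langle y\wedge b,y\wedge b'\rangle\le\tfrac12|y|^2|b-b'|^2\le\frac{1-c}{c}X.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:flat}
The space $\R^d$ and every half-space with $0$ on its boundary are good.
\end{lemma}
\begin{proof}
Sets close to $\R^d$ contain $B_{1/2}$. There \eqref{good} follows from interior estimates for $\Delta\delta\phi=-\delta F$ and $\Delta\phi=-\dd\delta\phi$.

Let $\varepsilon>0$. If $\Omega$ is close enough to a half-space, then $G=\Omega\cap B_1$ contains a ball of radius $1/4$, and any two outer unit normals on $\partial\Omega\cap B_{3/4}$ satisfy $\nu\cdot\nu'\ge1/(1+\varepsilon)$. Norms below refer to $G$. Put $X=|\phi|_1+\|F\|$. By the Poincar\'e inequality and \eqref{pbound}, $\|\phi\|+\|p\|\le CX$.

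Let $\psi=\chi\phi$, where $\chi\in C_0^\infty(B_{3/4})$ equals one on $B_{1/2}$. Then $\dd\psi=\dd\chi\wedge\phi$ and $\|-\Delta\psi+\delta(\chi p)\|\le CX$. Hence
\begin{equation}\label{lower}
|\psi|_1+|\dd\psi|_1+\|\delta\Delta\psi\|_{-1}\le CX .
\end{equation}
On $\partial G$, put $b=\partial_\nu\psi$, which vanishes outside $B_{3/4}$. The traces satisfy
\[
\nabla\psi=\nu\otimes b,\qquad\nu\wedge b=\dd\psi=0,\qquad\delta\psi=-\iota_\nu b .
\]
Thus each $\partial_i\psi$ has zero tangential trace, and \eqref{gaffney} gives
\begin{equation}\label{flat1}
|\psi|_2^2\le|\delta\psi|_1^2+|\dd\psi|_1^2 .
\end{equation}

For $v\in H^1(G)$, let $\mathcal Hv$ be the componentwise harmonic function with the same trace. Then $|v|_1^2=|\mathcal Hv|_1^2+\|\Delta v\|_{-1}^2$. Applying this to $\nabla\psi$ and $\delta\psi$ in \eqref{flat1}, and using \eqref{lower}, we get
\begin{equation}\label{flat2}
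\|\nabla\Delta\psi\|_{-1}^2+|\mathcal H\nabla\psi|_1^2\le|\mathcal H\delta\psi|_1^2+CX^2 .
\end{equation}
By Lemma~\ref{lem:algebra} and Kirszbraun's theorem, there is a map $\Psi$, defined on all of $\R^d\otimes{\rm Alt}^\ell\R^d$ and with Lipschitz constant $\sqrt{1+\varepsilon}$, such that $\delta\psi=\Psi(\nabla\psi)$ almost everywhere on $\partial G$. The form $\Psi(\mathcal H\nabla\psi)\in H^1$ has the same trace as $\delta\psi$. Dirichlet's principle therefore gives
\[
|\mathcal H\delta\psi|_1^2\le(1+\varepsilon)|\mathcal H\nabla\psi|_1^2 .
\]
So \eqref{flat2} implies $\|\nabla\Delta\psi\|_{-1}^2\le\varepsilon|\psi|_2^2+CX^2$. Finally, by \eqref{gaffney} and Lemma~\ref{lem:pressure}(ii),
\[
|\psi|_2^2\le\|\Delta\psi\|^2\le C\big(\|\nabla\Delta\psi\|_{-1}^2+|\psi|_1^2\big)\le C\varepsilon|\psi|_2^2+CX^2 ,
\]
where $C$ depends only on $d$. Choosing $\varepsilon$ small proves \eqref{good} with $r=1/2$.
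\end{proof}

\subsection{Induction on the density}

\begin{lemma}\label{lem:step}
Let $K$ be a convex cone whose spine $L$ has codimension at least two, and let $\varepsilon>0$. There are $\kappa\in(0,\frac18)$, $\eta\in(0,\frac14)$ and $C$ such that the following hold for every bounded $\Omega\in\mathcal C$ with $\dist_1(\Omega,K)\le3\eta$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $y\in\overline\Omega$, $|y|\le\frac14$ and $\Theta(\Omega_{y,\kappa})\le\Theta(K)+\eta$, then $\dist(y,L)<\kappa$.
\item Every local solution in $\Omega$ satisfies
\[
|\phi|_{1,U_{2\kappa}}^2\le\varepsilon\kappa^2|\phi|_{1,B_1}^2+C\|\rho_\Omega F\|_{\Omega\cap B_1}^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\gamma>1$, we can fix $\kappa$ with $C_K^2(2\kappa)^{2\gamma}\le\varepsilon\kappa^2/2$.

If (i) fails for arbitrarily small $\eta$, a limit point $y\in\overline K\setminus L$ satisfies $\Theta(K_{y,\kappa})\le\Theta(K)$. But $K\subset K_{y,\kappa}$, so these sets coincide in $B_1$. The closure of $K_{y,\kappa}$ contains $-ty$ for small $t>0$. Hence $-y\in\overline K$ and $y\in L$, a contradiction.

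If (ii) fails with $\eta=1/i$ and $C=i$ for all large $i$, we find $\Omega_i\to K$ and local solutions with
\[
|\phi_i|_{1,B_1}=1,\qquad\|\rho_{\Omega_i}F_i\|\to0,\qquad|\phi_i|^2_{1,U_{2\kappa}}\ge\varepsilon\kappa^2 .
\]
By \eqref{hardy} and Lemma~\ref{lem:compact}, a limit contradicts Lemma~\ref{lem:decay} and the choice of $\kappa$.
\end{proof}

\begin{lemma}\label{lem:allgood}
Every set in $\mathcal C$ is good.
\end{lemma}
\begin{proof}
Suppose not. By compactness, $\Theta$ attains its maximum $\theta$ over the sets that are not good, say at $\Omega_0$. By scaling, no $\Omega_0/r$ with $r\le1$ is good. Neither is their limit, the cone $K=\bigcup_{r>0}\Omega_0/r$. As $K\supset\Omega_0$, we have $\Theta(K)=\theta$. By Lemma~\ref{lem:flat}, the spine of $K$ has codimension at least two, and so $\theta\le1/2$. We show that $K$ is good, which is a contradiction.

Take $\kappa$ and $\eta$ from Lemma~\ref{lem:step} with $\varepsilon=9^{-d}/2$. The family $\{\Theta\ge\theta+\eta\}$ is compact and consists of good sets. So \eqref{good} holds on it with a uniform radius $c$ and a uniform constant.

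\emph{Step 1: the sets of low density.} Choose $r_*\in(0,\frac14)$ such that $\dist_1(K_{y,1/2},K)\le\eta/2$ for $|y|\le r_*$. Let $\Omega\in\mathcal C$ be bounded and smooth with $\dist_1(\Omega,K)<2^{-d-1}\eta$. Then $\dist_1(\Omega_{y,1/2},K)\le\eta$ for $|y|\le r_*$. For $i\ge0$, put $r_i=\kappa^i/2$ and
\[
S_i=\{y\in\overline\Omega\cap\overline{B}_{r_*}:\Theta(\Omega_{y,r_i})\le\theta+\eta\},\qquad N_i=\bigcup_{y\in S_i}B_{r_i}(y).
\]
Both sequences decrease, $S_0=\overline\Omega\cap\overline B_{r_*}$, and $N_0\subset N_{-1}:=B_1$. For $y\in S_i$, the inclusion $\Omega_{y,r_0}\subset\Omega_{y,r_i}$ gives
\begin{equation}\label{samecone}
\dist_1(\Omega_{y,r_i},K)\le\Theta(\Omega_{y,r_i})-\Theta(\Omega_{y,r_0})+\eta\le3\eta .
\end{equation}
Since $\theta+\eta<1$, the ball $B_{r_i}(y)$ meets $\partial\Omega$. Hence
\begin{equation}\label{rhobound}
\rho_\Omega\le2r_i\qquad\text{on }\Omega\cap N_i .
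\end{equation}

\emph{Step 2: a weighted gradient estimate.} Let $\phi\in H^2(\Omega\cap B_1)$ be a local solution. Put $E_i=r_i^{-2}|\phi|_{1,N_i}^2$ and $E_{-1}=|\phi|^2_{1,B_1}$. Take a maximal $r_i/4$-separated subset $\{y_a\}$ of $S_i$. The balls $B_{r_i}(y_a)\subset N_i$ overlap at most $9^d$ times.

Each $y\in S_{i+1}$ lies within $r_i/4$ of some $y_a$. By \eqref{samecone}, Lemma~\ref{lem:step}(i) applies to $\Omega_{y_a,r_i}$ and the point $(y-y_a)/r_i$. It shows that $B_{r_{i+1}}(y)\subset y_a+r_iU_{2\kappa}$. So these sets cover $N_{i+1}$. Rescaling Lemma~\ref{lem:step}(ii) and summing over $a$, we get
\[
E_{i+1}\le\tfrac12E_i+Cr_i^{-2}\|\rho_\Omega F\|^2_{\Omega\cap N_i}\qquad(i\ge0).
\]
By \eqref{rhobound}, $\sum_{i:\,x\in N_i}r_i^{-2}\rho_\Omega(x)^2\le8$ for every $x\in\Omega$. Therefore
\begin{equation}\label{sumE}
\sum_{i\ge-1}E_i\le C\big(|\phi|_{1,B_1}^2+\|F\|^2_{\Omega\cap B_1}\big).
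\end{equation}

\emph{Step 3: second derivatives.} By \eqref{rhobound}, $\Omega\cap B_{r_*}$ is the union of the layers $Y_i=\Omega\cap B_{r_*}\cap(N_i\setminus N_{i+1})$, $i\ge0$. Let $x\in Y_i$ and $t_i=r_{i+1}/2$. Since $x\notin S_{i+1}$, we have $\Theta(\Omega_{x,t_i})>\theta+\eta$. The uniform estimate \eqref{good}, rescaled, gives
\[
|\phi|^2_{2,\Omega\cap B_{ct_i}(x)}\le C\big(t_i^{-2}|\phi|^2_{1,B_{t_i}(x)}+\|F\|^2_{\Omega\cap B_{t_i}(x)}\big).
\]
Moreover $B_{t_i}(x)\subset N_{i-1}\setminus N_{i+2}$, because $\dist(x,S_i)<r_i$ and $\dist(x,S_{i+2})\ge r_{i+1}$. Summing over a maximal $ct_i$-separated subset of $Y_i$, we obtain
\[
|\phi|_{2,Y_i}^2\le C\big(E_{i-1}+\|F\|^2_{\Omega\cap(N_{i-1}\setminus N_{i+2})}\big).
\]
Each point lies in at most three of the sets $N_{i-1}\setminus N_{i+2}$. Summing over $i$ and using \eqref{sumE} gives \eqref{good} with $r=r_*$. Thus $K$ is good.
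\end{proof}

\subsection{The regularity theorem}

\begin{theorem}\label{thm:reg}
Let $\Omega\subset\R^d$ be a bounded convex domain, $1\le\ell\le d-1$ and $F\in L^2\Lambda^\ell$. The weak solution of \eqref{stokes} belongs to $H^2\Lambda^\ell\times H^1\Lambda^{\ell+1}$, and
\[
|\phi|_2+|p|_1\le C\|F\| .
\]
The constant depends only on $d$ and an upper bound for the ratio of the diameter of $\Omega$ to its inradius.
\end{theorem}
\begin{proof}
By scaling, let $\Omega$ have diameter one and contain a ball of radius $r_0$.

Suppose first that $\Omega$ is smooth. Then $\phi\in H^2$ by Lemma~\ref{lem:smooth}. For each $y\in\overline\Omega$, the set $\Omega-y$ lies in the compact family $\{\Theta\ge r_0^d\}$. By Lemma~\ref{lem:allgood}, \eqref{good} holds around $y$ with $r$ and $C$ depending only on $d$ and $r_0$. A covering of $\Omega$ and the energy estimate give $|\phi|_2\le C\|F\|$. Next, $p\in\dd H_0^1\Lambda^\ell\subset H_0\Lambda^{\ell+1}$ is closed and $\delta p=F+\Delta\phi$. So \eqref{gaffney} gives $|p|_1\le C\|F\|$.

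In general, exhaust $\Omega$ by increasing smooth convex domains $\Omega_i$. Let $(\phi_i,p_i)$ be the solutions on $\Omega_i$, extended by zero. They are bounded in $H_0^1\Lambda^\ell(\Omega)\times\dd H_0^1\Lambda^\ell(\Omega)$. Any weak limit satisfies $\dd\phi=0$ and \eqref{weak}, so it equals $(\phi,p)$. The uniform bound on $\Omega_i$ passes to the limit by lower semicontinuity.
\end{proof}

\begin{remark}\label{rem:top}\rm
For $\ell=d$, the formulation in \cite{CuiHuang} seeks $\phi\in H_0^1\cap L_0^2$ and has no pressure. Then $-\Delta\phi=F-c$ with a constant $c$. Testing with a bump function gives $|c|\le C\|F\|$, and \eqref{reg} follows from \eqref{gaffney}.
\end{remark}

\begin{example}\rm
Take $\ell=d-1$. On any bounded convex domain in $\R^d$, the solution of
\[
-\Delta v+\nabla p=F,\qquad\operatorname{div}v=0,\qquad v|_{\partial\Omega}=0,\qquad\int_\Omega p=0
\]
satisfies $\|v\|_2+\|p\|_1\le C\|F\|$.
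\end{example}

\begin{example}\rm
Take $\ell=1$. Let $u\in H_0^2$ solve $\Delta^2u=f\in H^{-1}$, and let $w\in H_0^1$ solve $-\Delta w=f$. Then $\phi=\dd u$ solves \eqref{stokes} with $F=\dd w$. Hence $\|u\|_3\le C\|f\|_{-1}$ on any bounded convex domain in $\R^d$.
\end{example}

\begin{remark}\rm
Convexity cannot be dropped, since \eqref{reg} fails at a re-entrant corner of a polygon \cite{Grisvard}. We do not know whether the constant in Theorem~\ref{thm:reg} can be taken to depend on $d$ alone, as it can for the Neumann problem in \cite{Tolksdorf}.
\end{remark}

\section{Decoupled finite element methods}\label{sec:fem}

\subsection{The discrete method}
Let $\Omega$ be a convex polytope with a shape-regular family of simplicial meshes, and let $0\le j\le d-1$ and $k\ge1$. The notation $\lesssim$ hides constants independent of $h$ and the data. Assume that $f\in L^2\Lambda^j$ with $\delta f=0$, and that $g\in L^2\Lambda^{j-1}$ is the codifferential of some $v\in H_0\Lambda^j$ with $\dd v\in H_0^1$.

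By \cite[Section 3]{CuiHuang}, the solution $u$ of \eqref{fourth} is found in three steps. First, $w\in H_0\Lambda^j$ solves $\delta\dd w=f$, $\delta w=0$. Second, $(\phi,p)$ solves \eqref{stokes} with $\ell=j+1$ and $F=\dd w$. Third, $\dd u=\phi$ and $\delta u=g$.

Let $\mathring V_k^i$ and $\mathring V_k^{i,-}$ be the full and trimmed finite element spaces of degree $k$ in $H_0\Lambda^i$ \cite{AFW}. Let $Q_h^i$ be the Hodge dual of the trimmed space of $(d-i)$-forms of degree $k$ without boundary conditions. Let $\Phi_h\subset H_0^1\Lambda^{j+1}$ have the shape functions $\mathbb P_k\Lambda^{j+1}(T)+b_T\,\delta\mathbb P_k\Lambda^{j+2}(T)$, where $b_T$ is the bubble function of the simplex $T$. We keep the conventions of \cite{CuiHuang} in the top degrees, so that $p_h$ has mean zero for $j=d-2$ and is absent for $j=d-1$.

The method of \cite[Section 4.2]{CuiHuang} is well-posed and its Lagrange multipliers vanish \cite[Theorem 4.8]{CuiHuang}. Its solution $(w_h,\phi_h,p_h,u_h)\in\mathring V_k^j\times\Phi_h\times Q_h^{j+2}\times\mathring V_{k+1}^{j,-}$ therefore satisfies
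\begin{subequations}\label{method}
\begin{align}
(\dd w_h,\dd v)&=(f,v),&(w_h,\dd\mu)&=0,\label{m1}\\
(\nabla\phi_h,\nabla\psi)+(\dd\psi+\delta\omega,p_h)&=(\dd w_h,\psi),&(\dd\phi_h,q)&=0,\label{m2}\\
(\dd u_h,\dd\chi)&=(\phi_h,\dd\chi),&(u_h,\dd\mu)&=(g,\mu),\label{m3}
\end{align}
\end{subequations}
for all $v\in\mathring V_k^j$, $\mu\in\mathring V_{k+1}^{j-1,-}$, $\psi\in\Phi_h$, $\omega\in Q_h^{j+3}$, $q\in Q_h^{j+2}$ and $\chi\in\mathring V_{k+1}^{j,-}$.

\subsection{Error analysis}
We use the Fortin operator $I_h$ onto $\Phi_h$ of \cite[Lemma 4.3]{CuiHuang}. We also use the $L^2$-bounded commuting projections $\Pi_k$ onto $\mathring V_k^{i,-}$ and $I_h^\delta$ onto $Q_h^{j+2}$ \cite{ChristiansenWinther}. For integers $1\le s\le k$, and forms with the corresponding boundary conditions,
\[
\|v-I_hv\|+h|v-I_hv|_1\lesssim h^{s+1}|v|_{s+1},\quad
\|v-\Pi_kv\|\lesssim h^s|v|_s,\quad\|q-I_h^\delta q\|\lesssim h^s|q|_s .
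\]
Put $\mathcal E_s=|\phi|_{s+1}+|p|_s+|\dd w|_s$. By \eqref{m1}, $\|\dd(w-w_h)\|\le\|\dd w-\Pi_k\dd w\|$. The proof of \cite[Lemma 4.14]{CuiHuang}, which does not use \eqref{reg}, shows that
\[
|\phi-\phi_h|_1+\|p-p_h\|\lesssim|\phi-I_h\phi|_1+\|p-I_h^\delta p\|+\|\dd(w-w_h)\| .
\]
Consequently
\begin{equation}\label{energyerr}
\|\dd(w-w_h)\|+|\phi-\phi_h|_1+\|p-p_h\|\lesssim h^s\mathcal E_s .
\end{equation}

\begin{theorem}\label{thm:fem}
Let $\Omega\subset\R^d$ be any convex polytope, $0\le j\le d-1$, and let $s$ be an integer with $1\le s\le k$. If $\mathcal E_s<\infty$, then
\begin{align}
\|\phi-\phi_h\|+\|\dd(u-u_h)\|&\lesssim h^{s+1}\mathcal E_s,\label{err1}\\
\|u-u_h\|&\lesssim h^{s+1}\mathcal E_s+\|u-\Pi_{k+1}u\| .\label{err2}
\end{align}
The last term is $\lesssim h^{s+1}|u|_{s+1}$ if $u\in H^{s+1}\Lambda^j$, and it can be omitted if $j=0$. Moreover, $\mathcal E_1\lesssim\|f\|$ always holds.
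\end{theorem}
\begin{proof}
The duality argument is that of \cite[Lemma 4.16]{CuiHuang}. Let $e=\phi-\phi_h$, and let $(\hat\phi,\hat p)$ solve \eqref{stokes} with load $e$. Theorem~\ref{thm:reg} and Remark~\ref{rem:top} give $\|\hat\phi\|_2+\|\hat p\|_1\lesssim\|e\|$.

Write $\hat\phi=\dd\hat u$ with $\hat u\in H_0\Lambda^j$. Then $\Pi_k\hat\phi=\dd\Pi_k\hat u$ is orthogonal to $\dd(w-w_h)$ by \eqref{m1}. Using \eqref{m2} and $\dd\hat\phi=0$, we find
\begin{align*}
\|e\|^2&=(\nabla e,\nabla\hat\phi)+(\dd e,\hat p)\\
&=(\nabla e,\nabla(\hat\phi-I_h\hat\phi))+(\dd e,\hat p-I_h^\delta\hat p)+(\dd(\hat\phi-I_h\hat\phi),p-p_h)\\
&\qquad+(\dd(w-w_h),I_h\hat\phi-\Pi_k\hat\phi)\\
&\lesssim h\big(|e|_1+\|p-p_h\|+\|\dd(w-w_h)\|\big)\|e\| .
\end{align*}
With \eqref{energyerr}, this gives $\|e\|\lesssim h^{s+1}\mathcal E_s$.

Let $\chi=\Pi_{k+1}u-u_h$. By \eqref{m3}, $(\dd(u-u_h),\dd\chi)=(e,\dd\chi)$. Hence $\|\dd\chi\|\le\|\phi-\Pi_{k+1}\phi\|+\|e\|\lesssim h^{s+1}\mathcal E_s$, and \eqref{err1} follows.

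Decompose $\chi=\dd\mu+\chi_0$, with $\mu\in\mathring V_{k+1}^{j-1,-}$ and $\chi_0$ orthogonal to $\dd\mathring V_{k+1}^{j-1,-}$. The discrete Poincar\'e inequality \cite{AFW} gives $\|\chi_0\|\lesssim\|\dd\chi\|$. Since $(u-u_h,\dd\mu)=0$, we also have $\|\dd\mu\|\le\|u-\Pi_{k+1}u\|$. This proves \eqref{err2}. For $j=0$, apply the Poincar\'e inequality to \eqref{err1} instead.

Finally, $\dd w\in H_0\Lambda^{j+1}$ is closed and $\delta\dd w=f$. So $\|\dd w\|_1\lesssim\|f\|$ by \eqref{gaffney} and the Poincar\'e inequality. Theorem~\ref{thm:reg} and Remark~\ref{rem:top} with $F=\dd w$ then give $\mathcal E_1\lesssim\|f\|$.
\end{proof}

\begin{remark}\rm
With $s=k$, Theorem~\ref{thm:fem} gives the $O(h^{k+1})$ estimates of \cite[Theorem 4.17]{CuiHuang} without the regularity hypothesis, and without the assumptions $u\in H^{k+2}$ and $w\in H^{k+1}$. With $s=1$ and $j=0$, it gives $\|u-u_h\|_1\lesssim h^2\|f\|$ for the biharmonic equation on every convex polytope in every dimension.
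\end{remark}

\end{document}
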